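# Every stability condition on a collapsed surface comes from a quadratic differential

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barbieri, Möller, Qiu and So studied Verdier quotients of the 3-Calabi–Yau category of an unpunctured marked surface. They identified a space of framed quadratic differentials with a union of components of the stability manifold. We prove that this union is the whole stability manifold. In particular, the stability manifold of the 3-Calabi–Yau category itself is connected.

## 1. Introduction

We work over an algebraically closed field $k$. Let $\mathbf S$ be a compact connected oriented surface with non-empty boundary and no punctures. Let $\mathbb M\subset\partial\mathbf S$ be a finite set meeting every boundary component. Fix a triangulation $T_0$ with at least one arc, and a set $\Delta$ of decorations, one in each triangle.

Let $\Gamma$ be the complete Ginzburg algebra of $T_0$. Put $\mathcal D=\operatorname{pvd}\Gamma$, with standard simples $S_i$, $i\in T_0$. For $I\subsetneq T_0$ put
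$$\mathcal V_I=\operatorname{thick}(S_i:i\in I),\qquad \mathcal D_I=\mathcal D/\mathcal V_I .$$
If $\overline{\mathbf S}_{\mathbf w}$ is obtained by collapsing a subsurface $\Sigma$ as in [BMQS], then $\mathcal D(\overline{\mathbf S}_{\mathbf w})=\mathcal D_I$, where $I$ consists of the arcs triangulating $\Sigma$.

A *heart* is the heart of a bounded t-structure. It is *finite* if it has finite length and finitely many simples. Let $\mathrm{EG}^\circ(\mathcal D)$ be the set of hearts reachable from the standard one by simple tilts. Let $\mathrm{EG}^\bullet(\mathcal D_I)$ consist of the images of those $\mathcal H\in\mathrm{EG}^\circ(\mathcal D)$ for which $\mathcal H\cap\mathcal V_I$ is a heart of $\mathcal V_I$ and a Serre subcategory of $\mathcal H$. The *principal part* is
$$\operatorname{Stab}^\bullet(\mathcal D_I)=\mathbb C\cdot\{\text{stability conditions with heart in }\mathrm{EG}^\bullet(\mathcal D_I)\}.$$

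### Previous results

Bridgeland and Smith [BS] described one component $\operatorname{Stab}^\circ(\mathcal D)$ by quadratic differentials. King and Qiu [KQ2] proved that it is simply connected. The main theorem of [BMQS] is an isomorphism
$$K:\operatorname{FQuad}^\bullet(\overline{\mathbf S}_{\mathbf w})\to\operatorname{Stab}^\bullet(\mathcal D(\overline{\mathbf S}_{\mathbf w}))$$
onto a union of components. The later extensions [CHQ, FL] treat further singularities and categories, again describing unions of components.

Whether other, "spurious", components exist is left open in [BS] and [BMQS]. The corresponding question for exchange graphs is left open in [BQ]. Connectedness of $\operatorname{Stab}(\mathcal D)$ is known for discs [AMY], and was still recorded as unknown in general in 2026 [KSW, §4]. Takeda [T] excluded spurious components for Fukaya categories of fully stopped surfaces, whose flat structures have no cone points of finite angle.

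### New results

A *height* on a heart $\mathcal A$ is a homomorphism $\mu:K_0(\mathcal A)\to\mathbb R$ that is positive on non-zero objects. On a finite heart, length is a height.

**Theorem 1.** *Let $I\subsetneq T_0$ be arbitrary.*

(a) *Every heart of $\mathcal D_I$ that admits a height lies in $\mathrm{EG}^\bullet(\mathcal D_I)$. In particular, every finite heart does.*

(b) $\operatorname{Stab}(\mathcal D_I)=\operatorname{Stab}^\bullet(\mathcal D_I)$.

**Theorem 2.** *For every collapse considered in [BMQS], the map $K$ is an isomorphism*
$$\operatorname{FQuad}^\bullet(\overline{\mathbf S}_{\mathbf w})\cong\operatorname{Stab}(\mathcal D(\overline{\mathbf S}_{\mathbf w}))$$
*onto the whole stability manifold. Its source consists exactly of the framed differentials whose horizontal line field is homotopic, relative to the boundary, to that of the base differential $q_0$.*

**Corollary 3.** (a) *$\operatorname{Stab}(\mathcal D)$ is connected and simply connected. In particular, every autoequivalence of $\mathcal D$ preserves $\operatorname{Stab}^\circ(\mathcal D)$.*

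(b) *If $\overline{\mathbf S}_{\mathbf w}$ has genus zero, then $\operatorname{Stab}(\mathcal D(\overline{\mathbf S}_{\mathbf w}))$ is contractible.*

As in [BMQS], punctured surfaces are not treated.

### Method

In §§2–3 we classify hearts with a height in the Fukaya category of a ribbon graph. We detect crossings of arcs as torsion morphisms, using a duality of the kind studied by Gnedin [G]. An argument in the style of Mukai's lemma shows that truncation creates no crossings. Non-crossing statements also play a central role in [T]. We then run a version of Rauzy induction.

In §4 we lift every heart of $\mathcal D_I$ to such a Fukaya category. Transfer in the opposite direction is due to Haiden [Hai], and our lifting is in the spirit of Polishchuk's induced t-structures [P]. In §§5–6 we show that the resulting hearts are reachable.

## 2. Ribbon graphs and arcs

A *graded ribbon graph* $\mathbb G$ consists of:

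- a finite set of half-edges;
- a fixed-point-free involution $h\mapsto\bar h$, whose orbits are the edges;
- a permutation $r$, whose orbits are the vertices;
- an integer degree for each *corner* $h\to rh$.

Corners form cycles called *faces*: the corner starting at $h$ is followed by the one starting at $\overline{rh}$. The *excess* of a face is the sum of $\deg-1$ over its corners. Call $\mathbb G$ *positive* if all corners have degree $\ge1$ and all faces have positive excess. In §§2–3, $\mathbb G$ is positive and connected.

For $j\in\mathbb Z$, the *turn* $(h,j)$ goes $j$ steps around a vertex, from $h$ to $r^jh$. Turns form a basis of a graded algebra $A^\circ$, whose product is concatenation or zero. Let $A=A(\mathbb G)\subset A^\circ$ be spanned by the positive turns ($j>0$) and the idempotents $e_E=(h,0)+(\bar h,0)$ of the edges $E=\{h,\bar h\}$. Put
$$\mathcal F=\mathcal F(\mathbb G)=\operatorname{per}A .$$

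The modules $P_E=e_EA$ form a simple-minded collection. That is, they generate, have no negative extensions, and satisfy $\dim\operatorname{Hom}(P_E,P_F)=\delta_{EF}$. So they are the simples of a finite heart. The category $\mathcal F$ is Krull–Schmidt, and its graded Hom spaces are bounded below and finite-dimensional in each degree.

Objects of $\mathcal F$ are twisted complexes: finite sums of shifts of the $P_E$, with a matrix $\delta$ over $A$ as differential. Morphism complexes consist of matrices, with $df=\delta f-(-1)^{|f|}f\delta$.

### The geometric model

In §§2–3, $\mathbf S$ denotes the thickening of $\mathbb G$ and $\Delta$ its vertex set. A line field on $\mathbf S\setminus\Delta$, together with gradings of the edges, assigns a degree to each corner. This gives a bijection between homotopy classes of such data and degree functions. Fix data inducing the given degrees.

Give $\mathbf S\setminus\Delta$ a hyperbolic metric with geodesic boundary and cusps at $\Delta$. An *arc* is a geodesic from cusp to cusp, possibly self-intersecting.

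Blow up $\Delta$ into fully marked circles, and mark one interval on each component of $\partial\mathbf S$. One extra arc in each face completes the edges to a full formal arc system. Thus $\mathcal F$ is the subcategory generated by the edges in the Fukaya category of [HKK]. We use the following standard facts from [HKK, §§3–4, especially Theorem 4.3].

**(F1)** Every object is a finite direct sum of strings and bands. A *string* is a twisted complex on a sequence of shifted oriented edges $E_1,\dots,E_l$. Its differential consists of one positive turn, in either direction, between the terminal half-edge of each $E_j$ and the initial half-edge of $E_{j+1}$. A *band* is defined in the same way from a cyclic sequence, tensored with a vector space, with one turn multiplied by an invertible matrix. Strings correspond to graded arcs, and regrading is shifting.

**(F2)** A set $\mathbb K$ of disjoint simple graded arcs is itself a graded ribbon graph, and $\operatorname{End}^*(\bigoplus\mathbb K)=A(\mathbb K)$. A complementary polygon has excess $-2$. If it is a triangle, its corners form an exact triangle. The degree of a full turn at a vertex, and the excess of a complementary annulus along a component of $\partial\mathbf S$, are winding numbers. They are therefore the same for $\mathbb K$ as for $\mathbb G$.

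**(F3)** In the universal cover of $\mathbf S\setminus\Delta$, completed by its cusps, $\mathbb G$ lifts to a tree. An arc $X$ lifts to a string $\tilde X$ along the path in the tree joining its endpoints, and
$$\operatorname{Hom}^*(X,Y)=\bigoplus_{g\in\pi_1(\mathbf S\setminus\Delta)}\operatorname{Hom}^*(\tilde X,g\tilde Y).$$
Each summand is computed in a disc, whose category is a derived category of type $A$. It is one-dimensional if the two lifts coincide or cross. If they share exactly one endpoint, it is spanned by the positive turn from the first to the second, if there is one. The cone of this turn is the third side of the ideal triangle they span. In all other cases the summand is zero.

### Three lemmas

Choose signs $s(h)=-s(\bar h)\in\{\pm1\}$. Let $\sigma$ be the involution of $A^\circ$ that multiplies a turn from $h$ to $h'$ by $s(h)s(h')$. It preserves $A$. Let $\Theta$ be the additive functor on $\mathcal F$ that replaces $\delta$ by $-\sigma(\delta)$ and applies $\sigma$ to morphisms of degree zero.

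**Lemma 2.1.** *$\Theta X\cong X$ for every $X\in\mathcal F$.*

*Proof.* By (F1) we may assume that $X$ is a string or a band. Let $h_j^-$ and $h_j^+$ be the initial and terminal half-edges of $E_j$. Rescale the $j$-th term by $s(h_j^+)$. The entry joining terms $j$ and $j+1$ is multiplied by
$$s(h_j^+)s(h_{j+1}^+)=-s(h_j^+)s(h_{j+1}^-).$$
This is the effect of $-\sigma$. ∎

Put $L=A^\circ/A$, $Y^\circ=Y\otimes_AA^\circ$ and $NY=Y\otimes_AL[-1]$. In the derived category of $A$ there is a functorial triangle
$$NY\xrightarrow{\ \nu\ }Y\to Y^\circ .$$

**Lemma 2.2.** *$\operatorname{Hom}^i(X,NY)\cong\operatorname{Hom}^{1-i}(Y,X)^*$ for all $X,Y\in\mathcal F$.*

*Proof.* Define $\operatorname{Tr}:A^\circ\to k$ by $\operatorname{Tr}(h,0)=s(h)$, and zero on all other turns. It vanishes on $A$ and satisfies $\operatorname{Tr}(ax)=\operatorname{Tr}(x\sigma(a))$.

The space $L$ has a basis consisting of the negative turns and one element $(h,0)$ for each edge. Hence $\operatorname{Tr}(xa)$ is a degreewise perfect pairing $L\times A\to k$.

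It follows that $\langle f,g\rangle=\sum_j\operatorname{Tr}((fg)_{jj})$ is a perfect pairing between the complexes $\operatorname{Hom}^\bullet(X,Y\otimes L)$ and $\operatorname{Hom}^\bullet(\Theta Y,X)$. For $|f|+|g|=-1$,
$$\langle df,g\rangle=\langle f,\ g\,\sigma(\delta_Y)-(-1)^{|f|}\delta_Xg\rangle=-(-1)^{|f|}\langle f,dg\rangle .$$
Pass to cohomology and apply Lemma 2.1. ∎

Call $X$ *torsion-free* if $\operatorname{End}^*(X)\to\operatorname{End}^*_{A^\circ}(X^\circ)$ is injective. Equivalently, $\nu$ induces the zero map $\operatorname{Hom}^*(X,NX)\to\operatorname{End}^*(X)$.

**Lemma 2.3.** *An object is torsion-free if and only if it is a sum of simple graded arcs whose underlying arcs are pairwise disjoint or equal.*

*Proof.* Over $A^\circ$, each $P_E$ splits into two summands, one for each half-edge, and every turn becomes an isomorphism between two such summands. So $X^\circ=0$ for a band $X$, and a torsion-free object has no band summands.

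For arcs, the decomposition in (F3) is compatible with passage to $A^\circ$. In the cover, $\tilde X^\circ$ splits over the vertices of the tree. At an inner vertex of its path, its component is the cone of an isomorphism. So its non-zero components are exactly those at the two endpoints.

A morphism between crossing lifts therefore becomes zero. An identity survives. A turn at a common endpoint $v$ also survives: its cone does not end at $v$, so the turn is an isomorphism on the $v$-components. By (F3) these are all the cases. ∎

## 3. Hearts of $\mathcal F(\mathbb G)$

Fix a heart $\mathcal A\subset\mathcal F$, with truncations $\tau$ and cohomology functors $H^i$.

**Proposition 3.1.** *If $M$ is torsion-free, so is $\bigoplus_iH^i(M)$.*

*Proof.* By Lemma 2.2,
$$\operatorname{Hom}(U,NV)=0\quad\text{for }U\in\mathcal F^{\ge a},\ V\in\mathcal F^{\le a-2}.\tag{1}$$
Let $X,Y$ be shifts of $M$, and let $u:H^0X\to NH^0Y[p]$. We must show that $\nu u=0$. This is clear for $p<0$, and (1) gives $u=0$ for $p\ge2$. So let $p\in\{0,1\}$.

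The obstruction to lifting $u$ to $N\tau_{\le0}Y[p]$ lies in $\operatorname{Hom}(H^0X,N(\tau_{\le-1}Y)[p+1])$. The obstruction to extending such a lift to $\tau_{\ge0}X$ lies in $\operatorname{Hom}((\tau_{\ge1}X)[-1],N\tau_{\le0}Y[p])$. Both groups vanish by (1). So $u$ is induced by some $v:\tau_{\ge0}X\to N\tau_{\le0}Y[p]$.

The composite
$$X\to\tau_{\ge0}X\xrightarrow{\nu v}(\tau_{\le0}Y)[p]\to Y[p]$$
factors through $\nu:NY[p]\to Y[p]$, so it is zero by hypothesis. Hence the induced map $\tau_{\le0}X\to(\tau_{\le0}Y)[p]$ factors through $(\tau_{\ge1}Y)[p-1]\in\mathcal F^{\ge1}$, and is zero.

Thus $\nu u$ vanishes after composition with $\tau_{\le0}X\to H^0X$. So it factors through $(\tau_{\le-1}X)[1]\in\mathcal F^{\le-2}$. Its target lies in $\mathcal F^{\ge-1}$, so $\nu u=0$. ∎

A *spine* is a set of disjoint simple arcs with vertex set $\Delta$ whose complement consists of one annulus along each component of $\partial\mathbf S$.

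**Theorem 3.2.** *If $\mathcal A$ has a height $\mu$, then $\mathcal A$ is finite. Its simples form a graded spine whose corners all have degree $\ge1$.*

*Proof.* A *system* is a set $\mathbb K$ of disjoint simple graded arcs that lie in $\mathcal A$ and generate $\mathcal F$ under shifts and cones. Its corners have degree $\ge0$.

Systems exist. Indeed, $A$ is torsion-free, so by Proposition 3.1 and Lemma 2.3 we may take the indecomposable summands of the $H^i(A)$. The number of disjoint simple arcs is bounded, so every system lies in a maximal one.

**Step 1. Every complementary region of a system is a polygon or a boundary annulus.**

Under $K_0(\mathcal F)\otimes\mathbb Z/2=H_1(\mathbf S,\Delta;\mathbb Z/2)$, a string maps to the class of its arc. Since $\mathbb K$ generates, $H_1(\mathbf S,\mathbb K\cup\Delta;\mathbb Z/2)=0$.

By excision, each component of the complement of a regular neighbourhood of $\mathbb K\cup\Delta$ has genus zero, one inner boundary circle, and at most one circle in $\partial\mathbf S$. No vertex is isolated, since $\mathbf S$ would then be a disc or sphere with only one vertex. We now identify these regions with the faces of $\mathbb K$.

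**Step 2. Kernels.**

Let $p:E\to F$ be a positive turn of $\mathbb K$ of degree $0$, starting at $h$. Let $a:D\to E$ be the corner ending at $\bar h$. We claim:

$(*)$ *If $0\ne\ker p\in\operatorname{add}\mathbb K$, then $a$ has degree $0$ and is a monomorphism.*

By (F2), the graded morphisms from $\operatorname{add}\mathbb K$ to $E$ that are killed by $p$ are exactly those factoring through $a$. So the inclusion $j:\ker p\to E$ equals $aj'$ for some $j'$. There are no negative extensions in $\mathcal A$, so $\deg a=0$. Since $pa=0$, we also have $a=ja'$, and then $a'j'=1$. As $D$ is indecomposable, $j'$ is an isomorphism. This proves $(*)$.

**Step 3. Maximal systems are tight.**

Call a system *tight* if each face is a triangle, or an annulus whose corners all have degree $\ge1$.

Let $\mathbb K$ be maximal. Polygons have excess $-2$, so it suffices to show that a face with a corner $p$ of degree $0$ is a triangle. Such a face has at least two sides, because annuli have positive excess. So $C=\operatorname{Cone}(p)$ can be drawn inside the face as a simple arc cutting off this corner.

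Apply Proposition 3.1 to $C\oplus\bigoplus\mathbb K$. By maximality, $\ker p$ and $\operatorname{coker}p$ lie in $\operatorname{add}\mathbb K$.

If $p$ is a monomorphism, then $C\in\mathbb K$. All three sides of the ideal triangle spanned by $p$ are then lifts of arcs of $\mathbb K$, so the face is a triangle. If $p$ is not a monomorphism, then by $(*)$ the preceding corner of the same face is a monomorphism of degree $0$. The same argument applies to it.

By (F2), every triangle of a system has corner degrees $0,0,1$. So it is a short exact sequence in $\mathcal A$.

**Step 4. Flips.**

Choose a tight system $\mathbb K$ with the least possible number of triangles, and suppose this number is positive. Among the sides of triangles, let $E$ have the largest height. Then $E$ can occur in a triangle only as the middle term. In particular $\mathbb K^-=\mathbb K\setminus\{E\}$ is still a system.

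Suppose $E$ borders an annulus. Deleting $E$ merges a triangle into this annulus. Each corner of the new face either contains a corner of the old annulus or is the degree $1$ corner of the triangle. So $\mathbb K^-$ is tight with fewer triangles, a contradiction.

Hence $E$ separates two distinct triangles
$$0\to U\to E\to V\to0,\qquad 0\to U'\to E\to V'\to0 .$$
They form a quadrilateral face of $\mathbb K^-$. One of its corners is the composite $g:U\to E\to V'$, and its other diagonal is $E'=\operatorname{Cone}(g)$.

We claim that a shift of $E'$ lies in $\mathcal A$. By Proposition 3.1, $\mathbb K^-$ and the summands of $\ker g$ and $\operatorname{coker}g$ form a system. Extend it to a maximal system $\mathbb K^+$. By Step 3, $\mathbb K^+$ contains a diagonal of the quadrilateral. If this diagonal is $E'$, the claim holds.

Otherwise $\mathbb K^+\supset\mathbb K$. The corner ending at the other end of $U$ is then $V\to U[1]$, of degree $1$. So $(*)$ gives $\ker g=0$, and again $E'\in\mathcal A$.

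Regrade $E'$ so that it lies in $\mathcal A$. Then $\mathbb K^-\cup\{E'\}$ is tight and has the same number of triangles. We have $\mu(E')=|\mu(U)-\mu(V')|$, and hence
$$\mu(E)-\mu(E')=\min\{\mu(V)+\mu(V'),\ \mu(U)+\mu(U')\}\ \ge\ \min_{\mathbb K}\mu.\tag{2}$$

**Step 5. Termination.**

Repeating Step 4 gives an infinite sequence of systems $\mathbb K_t$. Let $d_t$ be the drop (2) at time $t$, and let $m_t=\min_{\mathbb K_t}\mu$. The total height of $\mathbb K_t$ stays positive, so $d_t\to0$. By (2), $m_t\to0$.

Since $\mathbf S$ is connected and has boundary, some arc $E_0$ of the initial system separates a triangle from an annulus. This arc is never flipped, and it remains a side of a triangle. So every flipped arc has height at least $\mu(E_0)$.

For all $t$ beyond some $t_0$, every new arc therefore has height at least $\mu(E_0)/2$. Then $m_t\ge\min(m_{t_0},\mu(E_0)/2)$ for all $t\ge t_0$, a contradiction.

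So some tight system has no triangles. It is a spine with all corner degrees $\ge1$, hence a simple-minded collection by (F2). The heart it generates is contained in $\mathcal A$, so it equals $\mathcal A$. ∎

If $\mathbb G$ is disconnected, then $\mathcal F(\mathbb G)$ and its hearts split over the components. So hearts with a height are finite in that case too.

## 4. Lifting hearts from $\mathcal D_I$

Return to the setting of §1. Let $\mathbb G_0$ be the dual graph of $T_0$, with vertex set $\Delta$. Give each corner the degree
$$1+\#\{\text{boundary sides of its triangle that it passes}\}.$$
Every full turn $c_h$ has degree $3$. The excess of a face is the number of marked points on the corresponding boundary component. So $\mathbb G_0$ is positive.

Put
$$A=A(\mathbb G_0),\qquad w=\sum_hs(h)c_h,\qquad B=A/wA .$$
We have $wa=\sigma(a)w$. The element $w$ is invertible in $A^\circ$, so it is not a zero divisor.

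**Lemma 4.1.** *There is an equivalence $\mathcal D\simeq\operatorname{per}B$ sending $S_i$ to $e_iB$.*

*Proof.* The $S_i$ generate $\mathcal D$. The $A_\infty$-products on their Ext algebra are dual to the differential of $\Gamma$ [KY, Appendix A.15]. The potential is cubic, so only the binary product is non-zero.

The Ext algebra is symmetric Frobenius of degree $3$. It has the arrows as a basis in degree $1$, the dual basis in degree $2$, and one element per vertex in degrees $0$ and $3$. A product of three arrows is non-zero exactly when they go around a triangle. Each arrow lies in at most one triangle, so after rescaling these products have trace $1$.

This also describes $B$, for the appropriate orientation of $\mathbf S$. The arrows are the turns of degree $1$. Their duals are the complementary turns of degree $2$, and $c_h=c_{\bar h}$ in degree $3$. ∎

Put $\mathcal F_I=\operatorname{per}A/\operatorname{thick}(P_i:i\in I)$. The next lemma is an instance of the construction in [CJS].

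**Lemma 4.2.** *$\mathcal F_I\simeq\mathcal F(\mathbb G_I)$ for a positive ribbon graph $\mathbb G_I$ with edge set $T_0\setminus I$, compatibly with the $P_i$.*

*Proof.* The algebra $A$ is the path algebra on the corners, modulo products of two consecutive corners of a face. It is quadratic monomial, hence Koszul. So it has a semi-free resolution with one arrow $[a_1|\cdots|a_l]$, of degree $1+\sum(\deg a_j-1)$, for every run of consecutive corners along a face. The differential is the signed sum of the ways to split a run in two.

Up to direct summands, the quotient is computed by deleting the vertices in $I$ from this dg quiver [Ke, §7]. What remains is the analogous resolution for the ribbon graph $\mathbb G_I$ whose corners are the minimal runs beginning and ending outside $I$. These have degree $\ge1$, and surviving faces keep their excess.

No summands need to be added, because the $P_i$ generate $\mathcal F(\mathbb G_I)$ under shifts and cones. ∎

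Let $\iota=-\otimes^{\mathbf L}_AB$, and let $\rho$ be its right adjoint, restriction of scalars. Both preserve perfect modules. Since $wa=\sigma(a)w$, the functor $\Theta$ on $\operatorname{per}A$ is $-\otimes_AwA[3]$. On $\operatorname{per}B$ put $\Theta=-\otimes_B(wA/w^2A)[3]$. It is again given by $\delta\mapsto-\sigma(\delta)$, so $\Theta^2\cong\mathrm{id}$. Moreover $\rho\Theta\cong\Theta\rho$.

The sequence $0\to wA\to A\to B\to0$ shows that $\operatorname{Tor}^A_1(B,B)=wA/w^2A$ and that the higher Tor groups vanish. We obtain triangles
$$\Theta X[-3]\to X\to\rho\iota X,\qquad \Theta M[-2]\to\iota\rho M\to M.\tag{3}$$

The functors $\iota,\rho,\Theta$ preserve the subcategories generated by $I$. For $\rho$ this holds because $\rho(e_iB)=\operatorname{Cone}(P_i[-3]\to P_i)$. So the functors, the adjunction and the triangles (3) descend to
$$\iota:\mathcal F_I\rightleftarrows\mathcal D_I:\rho .$$
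The isomorphisms $\Theta X\cong X$ of Lemma 2.1 persist in $\mathcal F_I$. The first triangle therefore gives exact sequences
$$\operatorname{Hom}^{j-3}(X,Y)\to\operatorname{Hom}^j(X,Y)\xrightarrow{\iota}\operatorname{Hom}^j(\iota X,\iota Y)\to\operatorname{Hom}^{j-2}(X,Y).$$
By Lemma 4.2, $\operatorname{Hom}^*(X,Y)$ is bounded below, and $\iota$ is injective in its lowest non-zero degree. We conclude:

$(\dagger)$ *If either $\operatorname{Hom}^{<0}(X,Y)$ or $\operatorname{Hom}^{<0}(\iota X,\iota Y)$ vanishes, then $\iota$ is bijective on $\operatorname{Hom}^j(X,Y)$ for all $j\le1$.*

In particular, $\iota$ preserves simple-minded collections. It is t-exact for the standard t-structures, and it kills no non-zero object.

**Proposition 4.3.** *For every heart $\mathcal A\subset\mathcal D_I$, the preimage $\mathcal A'=\iota^{-1}(\mathcal A)$ is a heart of $\mathcal F_I$, and $\iota:\mathcal A'\to\mathcal A$ is an equivalence.*

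*Proof.* **Step 1: $\Theta$ preserves $\mathcal A$.** Let $0\neq M\in\mathcal A$, and put $C=\iota\rho M$. Since $\rho\Theta M\cong\Theta\rho M\cong\rho M$, (3) gives two triangles
$$\Theta M[-2]\to C\to M,\qquad M[-2]\to C\to\Theta M .$$
Let $a$ and $b$ be the lowest and highest degrees of the $\mathcal A$-cohomology of $\Theta M$.

If $b>0$, the first triangle gives $H^{b+2}C\neq0$, while the second gives $H^{b+2}C=0$. If $a<0$, the second gives $H^aC\ne0$, while the first gives $H^aC=0$. Hence $\Theta M\in\mathcal A$.

Consequently $\operatorname{Hom}(M,\Theta M[-1])=0$, and
$$\iota\rho M\cong M\oplus\Theta M[-2]\qquad(M\in\mathcal A).\tag{4}$$

**Step 2: every $M\in\mathcal A$ lifts.** Suppose that $\iota X\cong M\oplus M'[-m]$, with $M'\in\{M,\Theta M\}$ and $m\ge2$. By (4), such an $X$ exists for $m=2$.

Put $Y=\rho M'[-m]$, so that $\iota Y\cong M'[-m]\oplus\Theta M'[-m-2]$. Consider the morphism $\iota X\to\iota Y$ that is the identity on $M'[-m]$ and zero otherwise. By $(\dagger)$ it lifts to $X\to Y$. The fibre $X'$ of the lift satisfies
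$$\iota X'\cong M\oplus\Theta M'[-m-3].$$
So $m$ can be made arbitrarily large. For large $m$, a truncation in the standard t-structure separates $M$ from $M'[-m]$. The same truncation of $X$ is then a lift of $M$.

**Step 3: $\mathcal A'$ is a heart.** By Step 2 and $(\dagger)$, the functor $\iota:\mathcal A'\to\mathcal A$ is an equivalence, and $\mathcal A'$ has no negative extensions.

Let $X\ne0$, and let $H^b(\iota X)\cong\iota Y$ be the top $\mathcal A$-cohomology of $\iota X$. By $(\dagger)$, the map $\iota X\to\iota Y[-b]$ lifts to $X\to Y[-b]$. The image of its fibre under $\iota$ has fewer non-zero cohomology objects. Since $\iota$ kills no non-zero object, induction filters $X$ by shifts of objects of $\mathcal A'$, in the order required for a heart. So $\mathcal A'$ is a heart by [Br, Lemma 3.2]. ∎

Lemma 4.2, Proposition 4.3 and Theorem 3.2 together give:

**Corollary 4.4.** *Every heart of $\mathcal D_I$ with a height is finite, and its simples form a simple-minded collection.*

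## 5. Reachability in $\mathcal D$

Here a *triangulation* is a triangulation of $(\mathbf S,\mathbb M)$ with one decoration in each triangle, up to isotopy relative to $\Delta$. Its arcs join marked points and are called *open arcs*. Each can be flipped forwards or backwards.

An element $b$ of the surface braid group of $(\mathbf S,\Delta)$ has a class $\operatorname{AJ}(b)\in H_1(\mathbf S;\mathbb Z)$, the sum of the paths traced by the decorations. We use two known results.

**(T1)** Any two undecorated triangulations are connected by flips [Hat].

**(T2)** If $\operatorname{AJ}(b)=0$, then $bT_0$ is connected to $T_0$ by flips. Indeed, the braid twist group preserves the flip component of $T_0$ [Q], and it equals $\ker\operatorname{AJ}$. Both statements are given in [BMQS, §5.3].

Call a line field on $\mathbf S\setminus(\Delta\cup\mathbb M)$ *admissible* if it is tangent to $\partial\mathbf S$, radial near $\mathbb M$, and has the index of a three-pronged singularity at each decoration. Admissible homotopy classes form a torsor under $H^1(\mathbf S,\partial\mathbf S;\mathbb Z)$.

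A triangulation $T$ determines an admissible line field $\lambda_T$, tangent to its arcs and transverse to the dual spine $T^*$. Transversality grades $T^*$, with corner degrees given by the rule of §4. Put $\lambda_0=\lambda_{T_0}$.

For an oriented open arc $\gamma$, let $\omega(\gamma)\in\mathbb Z$ be its winding number relative to $\lambda_0$, counted in half-turns. By Poincaré–Hopf, the winding numbers of the sides of a once-decorated triangle sum to zero. Moving an arc across a decoration changes $\omega$ by $\pm1$, according to the direction. So, with a suitable sign convention,
$$\omega(b\gamma)=\omega(\gamma)+\operatorname{AJ}(b)\cdot\gamma.\tag{5}$$

Call $T$ *straight* if $\omega$ vanishes on its arcs. These arcs span $H_1(\mathbf S,\partial\mathbf S)$, so this means that $\lambda_T$ is admissibly homotopic to $\lambda_0$.

**Lemma 5.1.** *A triangulation is straight if and only if it is connected to $T_0$ by flips.*

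*Proof.* Flips preserve straightness, because the new arc bounds a decorated triangle together with two old sides.

Conversely, let $T$ be straight. By (T1) we can flip it to $bT_0$ for some braid $b$. By (5), $\operatorname{AJ}(b)$ has zero intersection with every arc of $T_0$. So $\operatorname{AJ}(b)=0$, and (T2) applies. ∎

For straight $T$, the admissible homotopy from $\lambda_T$ to $\lambda_0$ is unique up to homotopy, since $H^0(\mathbf S,\partial\mathbf S)=0$. It makes $T^*$ a simple-minded collection in $\mathcal F(\mathbb G_0)$. Let $\mathcal H_T\subset\mathcal D$ be the heart generated by $\iota(T^*)$.

**Lemma 5.2.** *If $T$ is straight, then $\mathcal H_T\in\mathrm{EG}^\circ(\mathcal D)$.*

*Proof.* If $T$ has only one arc, $\mathcal H_T$ is a shift of the standard heart and the claim is clear. Otherwise, by Lemma 5.1, it suffices to check that flips give simple tilts (compare [CHQ]).

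Let $E$ be dual to the arc being flipped. It has distinct endpoints, so it is rigid. By [KQ1, Proposition 5.4], the forward tilt replaces $E$ by $E[1]$ and each other simple $X$ by the universal extension
$$E\otimes\operatorname{Ext}^1(X,E)^*\to X'\to X.$$
By $(\dagger)$ we may compute this in $\mathcal F(\mathbb G_0)$. By (F2) and (F3), $X'$ is obtained by sliding $X$ along $E$ at each degree $1$ corner from $X$ to $E$. This gives the spine dual to the corresponding flip $T'$.

It remains to compare gradings. The fields $\lambda_T$ and $\lambda_{T'}$ are homotopic by a homotopy supported in the quadrilateral of the flip. The arcs $X$ and $X'$ have the same grading where they cross its sides. So each $X'$ has the grading prescribed by $T'$.

For $E$, consider a neighbouring half-edge. If it was slid, it now receives a turn of degree $0$ from $E$. If it was not, it has a turn of degree $2$ to $E$. In $(T')^*$ both turns must have degree $1$, so $T'$ prescribes the grading $E[1]$. ∎

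**Lemma 5.3.** *Every graded spine $\mathbb K$ in $\mathcal F(\mathbb G_0)$ with all corner degrees $\ge1$ equals $T^*$ for some straight $T$.*

*Proof.* From each corner of degree $d$, draw $d-1$ disjoint legs across the adjacent annulus. By (F2), the number of legs reaching a boundary component $\partial_j$ equals its number $m_j$ of boundary segments. Let one leg end on each segment. Every vertex has total degree $3$, so it becomes trivalent. The resulting graph is dual to a triangulation $T$.

The pairs $(\lambda_T,T^*)$ and $(\lambda_0,\mathbb K)$ have the same corner degrees. So they are homotopic, by a homotopy that may move on the boundary. Along $\partial_j$ this homotopy rotates the line field by an integer number $k_j$ of half-turns.

Moving all legs on $\partial_j$ by one step changes $k_j$ by $\pm1$. Indeed, in the local model $z^{-m_j-2}dz^2$, rotating $z$ through $2\pi/m_j$ rotates the horizontal line field by a half-turn.

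So we can choose the legs with all $k_j=0$. The homotopy can then be deformed to an admissible one. Hence $T$ is straight and induces the given gradings. ∎

## 6. Proofs of the main results

**Proof of Theorem 1(a).** First let $I=\varnothing$, and let $\mathcal A\subset\mathcal D$ have a height. By Proposition 4.3, Theorem 3.2 and Lemma 5.3, $\mathcal A=\mathcal H_T$ for a straight $T$. By Lemma 5.2, $\mathcal A\in\mathrm{EG}^\circ(\mathcal D)$.

For general $I$ we use Jin's reduction theorem [J, Theorem 3.1], in the following form. Let $R$ be part of a simple-minded collection in a Krull–Schmidt triangulated category $\mathcal T$, with extension closure $\mathcal R$. Assume that $\mathcal R$ is contravariantly finite in $R[>0]^\perp$ and covariantly finite in ${}^\perp R[<0]$. Then every simple-minded collection of $\mathcal T/\operatorname{thick}R$ is the image of $R'\setminus R$, for some simple-minded collection $R'\supset R$ of $\mathcal T$.

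Take $\mathcal T=\mathcal D$ and $R=\{S_i:i\in I\}$. Then $\mathcal R$ is the module category of a quotient of the Jacobian algebra of $T_0$, which is finite-dimensional. For $X\in R[>0]^\perp$, the functor $\operatorname{Hom}(-,X)$ on $\mathcal R$ is left exact and has finite-dimensional values. It is therefore representable, which gives a right approximation of $X$. The other condition is dual.

Now let $\mathcal A\subset\mathcal D_I$ have a height. By Corollary 4.4 and Jin's theorem, its simples lift to a simple-minded collection $R'\supset R$. Let $\mathcal H$ be the finite heart generated by $R'$. Then $\mathcal H\cap\mathcal V_I=\mathcal R$ is Serre in $\mathcal H$, and the image of $\mathcal H$ is $\mathcal A$. By the first case, $\mathcal H\in\mathrm{EG}^\circ(\mathcal D)$. So $\mathcal A\in\mathrm{EG}^\bullet(\mathcal D_I)$. ∎

**Proof of Theorem 1(b).** Let $(Z,\mathcal P)$ be a stability condition. Since $K_0(\mathcal D_I)$ is countable, only countably many phases occur. After a rotation we may assume that $\mathcal P(1)=0$. Then $\operatorname{Im}Z$ is a height on $\mathcal P(0,1]$, and (a) applies. ∎

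This argument uses neither local finiteness nor the support property. Both are therefore automatic on $\mathcal D_I$.

**Proof of Theorem 2.** The first assertion follows from Theorem 1(b) and [BMQS, Theorem 1.1].

By definition, $\operatorname{FQuad}^\bullet$ consists of the components whose partial triangulations $\mathbb A$ have a refinement connected to $T_0$ by flips. We claim that this holds exactly when $\omega$ vanishes on the arcs of $\mathbb A$. Necessity follows from Lemma 5.1.

Conversely, suppose that $\omega$ vanishes on $\mathbb A$, and take any refinement $T$. Orient the dual arcs so that $\gamma^*\cdot\gamma=1$. The chain $c=\sum_{\gamma\in T}\omega(\gamma)\gamma^*$ is a cycle by the triangle relation, and it is disjoint from $\mathbb A$. Pushing decorations along loops in $\mathbf S\setminus\mathbb A$ gives a braid $b$ that fixes $\mathbb A$ and has $\operatorname{AJ}(b)=-c$. By (5), $bT$ is a straight refinement of $\mathbb A$. Lemma 5.1 now proves the claim.

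Away from $\Sigma$, the field $\lambda_0$ is homotopic to the horizontal line field of $q_0$. For a saddle-free differential $q$, the arcs of its partial triangulation are horizontal trajectories, and they span $H_1(\overline{\mathbf S}_{\mathbf w},\partial)$. So $\omega$ vanishes on them exactly when the horizontal line fields of $q$ and $q_0$ are homotopic relative to the boundary. This homotopy class is locally constant in $q$, and saddle-free differentials are dense. ∎

**Proof of Corollary 3.** (a) For $I=\varnothing$, the principal part is the connected component $\operatorname{Stab}^\circ(\mathcal D)$ [BS]. It is simply connected by [KQ2]. Apply Theorem 1(b).

(b) Suppose there are $n$ zeros and $b$ poles. There is at least one arc, so $n+b\ge3$. Let $\mathcal Q$ be the space of differentials framed up to isotopies that may rotate the boundary. In genus zero, a differential is determined up to a scalar by its divisor. So $\mathcal Q$ is a $\mathbb C^*$-bundle over the contractible Teichmüller space $\mathcal T_{0,n+b}$.

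The map $\operatorname{FQuad}(\overline{\mathbf S}_{\mathbf w})\to\mathcal Q$ is a $\mathbb Z^b$-covering, whose deck group is generated by the one-step boundary rotations. By the local computation in Lemma 5.3, this group acts on classes of line fields through
$$\mathbb Z^b=H^0(\partial)\to H^1(\overline{\mathbf S}_{\mathbf w},\partial).$$
In genus zero this map is onto, and its kernel is the diagonal.

By Theorem 2, $\operatorname{FQuad}^\bullet\to\mathcal Q$ is therefore a $\mathbb Z$-covering. Its generator is the monodromy of the loop $e^{i\theta}q$, $0\le\theta\le2\pi$. So it is the universal cover of $\mathcal Q$, which is contractible. ∎
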